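# Scalar curvature, Ricci curvature and the least area of a minimal surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two area estimates for closed $n$-dimensional Riemannian manifolds with scalar curvature at least $1$ and Ricci curvature at least $-\varepsilon(n)$. No assumption is made about the volume, the diameter or the topology. First, such a manifold contains a non-zero stationary integral $2$-varifold of mass at most $c(n)$. Second, it admits a map to $\mathbb R^{n-2}$ such that every connected component of every fiber has area and diameter at most $c(n)$. This proves Gromov's conjecture on slicing by small surfaces for this class of manifolds, in all dimensions.

## 1. Introduction.

M. Gromov conjectured that a closed Riemannian manifold $M^n$ with scalar curvature $Sc\ge1$ can be sliced into small surfaces. That is, it should admit a map to an $(n-2)$-dimensional polyhedron whose fibers have diameter and area at most $c(n)$ (see [G2], section 3.10, and [LM]). The model is the product of a round $2$-sphere and a large manifold of dimension $n-2$. A companion question is whether $M^n$ contains a closed minimal surface of area at most $c(n)$. We answer both questions affirmatively when the Ricci curvature is non-negative or slightly negative. By a minimal surface we mean a non-zero stationary integral $2$-varifold, which is the object that min-max theory produces in arbitrary codimension.

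For $n=3$ both statements are known without any condition on the Ricci curvature. Small minimal surfaces were found by F. C. Marques and A. Neves [MN] and by A. Song [So], and the slicing by Y. Liokumovich and D. Maximo [LM]. For $n\ge4$ the part of the conjecture that concerns diameters is proved in the recent preprint [O]. The estimate $vol\,B(x,r)\le c(n)r^{n-2}$ for $Ric\ge0$, $Sc\ge1$ was obtained by G. Antonelli, by J. Ge, and by B. Kong and X. Zhu ([An], [Ge], [KZ]). These results do not bound areas, and we will not use them.

The area bounds known to us for $n\ge4$ require additional information. J. Zhu [Z] assumes that $M^n$ maps to $S^2\times T^{n-2}$ with non-zero degree. N. Wu and Z. Zhu [WZ] treat $4$-manifolds with $H_1=0$, two-sided Ricci bounds, bounded diameter and volume bounded from below.

Our starting point is the method by which A. Nabutovsky and R. Rotman [NR1], building on [G1], bounded the length of a stationary $1$-cycle. If there is no small stationary cycle, then every sphere of small cycles can be contracted through small cycles. One takes a complex $W$ that fills $M^n$ and goes through its cells in the order of increasing dimension. For each cell one adds the families of cycles assigned to its faces and contracts the sum. The Almgren correspondence turns these families into a chain in $M^n$ bounded by the fundamental cycle, which is absurd.

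To apply this method to surfaces one must send the $2$-cells of $W$ to chains of bounded area. If $W$ is simplicial, this means filling geodesic triangles, and the resulting estimates involve homological filling functions (see [NR2], [ZZ]). We use a different filling. Its cells are cut out by systems of hypersurfaces, one system for each scale $2^{-j}$. The $2$-cells lie in intersections of $n-2$ hypersurfaces, so the coarea formula bounds their areas. The scalar curvature allows us to arrange that at the largest scale no $n-1$ hypersurfaces meet. The $2$-cells of that scale are then closed surfaces, and the complex can be coned off without creating new $2$-cells.

Denote by $\alpha(M^n)$ the infimum of the masses of non-zero stationary integral $2$-varifolds in $M^n$.

**Theorem 1.** *For every $n\ge3$ there are positive constants $\varepsilon(n)$ and $c(n)$ with the following property. If a closed Riemannian manifold $M^n$ satisfies $Sc\ge1$ and $Ric\ge-\varepsilon(n)$, then $\alpha(M^n)\le c(n)$.*

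**Theorem 2.** *Under the same assumptions there is a map $F:M^n\to\mathbb R^{n-2}$, piecewise linear with respect to a triangulation of $M^n$, such that every connected component of every fiber of $F$ has diameter and $2$-dimensional Hausdorff measure at most $c(n)$.*

**Remark.** Collapsing each component to a point, we obtain the map to an $(n-2)$-dimensional polyhedron required by the conjecture. A fiber of $F$ can have many components, so Theorem 1 does not follow by applying min-max theory to $F$. (Compare the $3$-spheres with $Sc\ge1$ and unbounded width in [Mo].) We do not know how to remove the assumption on the Ricci curvature from either theorem.

## 2. Basic definitions.

Throughout the paper $M=M^n$ is closed and connected, $B(x,r)$ is a closed ball, and $c$ denotes various positive constants that depend only on $n$. If $Ric\ge-1$ and $r\le1$, the Bishop–Gromov inequality shows that $B(x,100r)$ has volume at most $cr^n$, and that its $r$-separated subsets have at most $c$ points. We use this without further mention.

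Let $\mathcal Z$ be the group of integral $2$-cycles in $M$. We write $\mathbf M$ for the mass of a current or a varifold, and $|T|$ for the varifold of a current $T$. The distance between varifolds $V,V'$ is the supremum of $\int\zeta\,dV-\int\zeta\,dV'$ over $1$-Lipschitz functions with $|\zeta|\le1$. It makes each set $\{\mathbf M(V)\le a\}$ compact. We need three standard facts (see [F], [A], and [P], section 2.1).

- **(F1)** The total variation of $|T|-|T'|$ is at most $\mathbf M(T-T')$.
- **(F2)** If $T_i\to T$ weakly and $\limsup\mathbf M(T_i)\le\mathbf M(T)$, then $|T_i|\to|T|$.
- **(F3)** There are $\mu,C>0$, depending on $M$, such that every integral cycle $T$ of positive dimension and mass at most $\mu$ bounds an integral current of mass at most $C\mathbf M(T)$. In dimension $n$ such a cycle is zero.

**Definition 1.** Let $I=[0,1]$. A *$\delta$-family* is a map $f:I^m\to\mathcal Z$ with finitely many values such that every point has a neighborhood in which any two values differ by a cycle of mass at most $\delta$. Put $\mathbf M(f)=\max_x\mathbf M(f(x))$. The family is *based* if it vanishes on $\partial I^m$. A *$\delta$-homotopy* is a $\delta$-family on $I^m\times I$ that vanishes on $\partial I^m\times I$.

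The sum of a $\delta$-family and a $\delta'$-family is a $(\delta+\delta')$-family. Two $\delta$-homotopies can be concatenated into a $\delta$-homotopy by inserting a stationary one between them.

**Definition 2.** A cycle $T\in\mathcal Z$ is *$\epsilon$-reducible* in an open set $U$ if for every $\delta>0$ there is a $\delta$-family $D:I\to\mathcal Z$ of cycles supported in $U$ such that
$$D(0)=0,\qquad \mathbf M(T+D(t))\le\mathbf M(T)+\delta,\qquad \mathbf M(T+D(1))\le\mathbf M(T)-\epsilon .$$

**Theorem A ([P], 3.9 and 3.13).** *Let $V$ be a stationary $2$-varifold that is not integral. Then there are a point $p$ and annuli $U=\{s<d(p,\cdot)<r\}$, with $s>0$ and $r$ arbitrarily small, with the following property. For some $\epsilon=\epsilon(U)>0$, all cycles $T$ with $|T|$ sufficiently close to $V$ are $\epsilon$-reducible in $U$.*

This is the contrapositive of Pitts' theorem that a stationary varifold which is almost minimizing in small annuli is integral. His Theorem 3.9 permits the use of the mass norm after the annuli are slightly enlarged.

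We use $RCD(0,N)$ spaces $(Y,d,\mathfrak m)$ only through the following properties. These are proper geodesic spaces with a measure of full support. Put $v(x,r)=\mathfrak m(B(x,r))/r^N$.

**Theorem B.**

1. ([GMS]) *The class $RCD(0,N)$ is invariant under rescaling of $d$ and of $\mathfrak m$. With the measure of the unit ball normalized, it is compact in the pointed measured Gromov–Hausdorff topology. Pointed $n$-manifolds $(M_i,p_i)$ with $Ric\ge-\kappa_i$, $\kappa_i\to0$, subconverge to an $RCD(0,n)$ space.*
2. ([St]) *Let $0<t<1$. The points $\gamma(t)$, where $\gamma:[0,1]\to Y$ is a minimizing geodesic from $p$ to a point of $B(p,r)$, form a set of measure at least $t^N\mathfrak m(B(p,r))$. In particular, $v(p,\cdot)$ is non-increasing.*
3. ([Gi]) *If $N\ge2$ and $Y$ contains a line, then $Y=\mathbb R\times Y'$, where $Y'$ is $RCD(0,N-1)$.*
4. ([DG1]) *If $v(x,\cdot)$ is constant, then $Y$ is a metric cone with vertex $x$.*
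5. ([CC1]) *If the manifolds in (1) converge to $\mathbb R^k\times Y'$, then there are harmonic functions $u_1,\dots,u_k$ on $B(p_i,2)$ with $|\nabla u_a|\le c$ such that the averages of $|\mathrm{Hess}\,u_a|^2$ and $|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|$ tend to zero as $i\to\infty$.*

**Theorem C ([BDG]).** *For all sufficiently small $\ell>0$, the manifold $M$ has a triangulation in which every $n$-simplex has diameter at most $\ell$ and is parametrized by a $c$-bi-Lipschitz map of the regular Euclidean simplex with edge $\ell$.*

## 3. A Morse-theoretic lemma for families of 2-cycles.

The next lemma combines the arguments of [P], 4.3 and 4.10, while keeping track of the mass during the homotopy. Statements of this kind are used in [NR2] and [ZZ]. We include a proof of the version that we need.

**Lemma 3.** *Assume that $\alpha(M)>a$. For every $m\ge0$ and $\delta>0$ there is $\delta'>0$ such that every based $\delta'$-family $f$ on $I^m$ with $\mathbf M(f)\le a$ is joined to zero by a $\delta$-homotopy $H$ with $\mathbf M(H)\le\mathbf M(f)+\delta$.*

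**Proof.** We divide the argument into five steps.

**3.1. Reduction to one level.** It suffices to prove the following assertion.

$(*)$ *For every $L\in(0,a]$ there is $\eta>0$ such that for every $\delta>0$ there is $\delta'>0$ with the following property. Every based $\delta'$-family $f$ with $\mathbf M(f)\le L+\eta$ is joined to a family of mass at most $L-\eta$ by a $\delta$-homotopy of mass at most $\mathbf M(f)+\delta$.*

Indeed, cover $[\delta/2,a]$ by finitely many, say $s$, of the intervals $(L-\eta,L+\eta)$. Choose $\delta=\delta_s\ge\dots\ge\delta_0$ so that $\delta_{i-1}$ serves as $\delta'$ for $\delta_i$ in all these intervals. Starting from a $\delta_0$-family, repeatedly apply $(*)$ to an interval that contains the current mass. The mass decreases, and no interval is used twice. After at most $s$ steps it is less than $\delta/2$, and the jump to zero is then a $\delta$-homotopy.

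**3.2. Stationary varifolds of mass $L$.** Let $\mathcal V$ be the space of $2$-varifolds of mass at most $a+1$. The stationary varifolds of mass $L$ form a compact subset $\mathcal S$, and none of them is integral. By Theorem A and compactness, there are an open set $\mathcal N\supset\mathcal S$ in $\mathcal V$ and $\epsilon>0$ with the following property. Every cycle $T$ with $|T|\in\mathcal N$ is $\epsilon$-reducible in each of $3^m$ concentric annuli, whose radii $s_i<r_i$ satisfy $r_{i+1}<s_i/4$.

**3.3. A flow that decreases the mass.** Denote the first variation of $V$ along a vector field $X$ by $V'(X)$. Choose a $C^1$-dense sequence of smooth vector fields $X_i$, and numbers $b_i>0$ with $\sum b_i\|X_i\|_{C^3}^2$ small. Put
$$X_V=-\sum b_iV'(X_i)X_i,\qquad e(V)=\sum b_iV'(X_i)^2 ,$$
and let $\phi_{V,t}$ be the flow of $X_V$. We have $V'(X_V)=-e(V)$ and $\|X_V\|^2_{C^2}\le e(V)\sum b_i\|X_i\|^2_{C^2}$. The second derivative of the mass along the flow is bounded by a constant times $\|X_V\|_{C^2}^2$. So, for small $b_i$ and $t\in I$, the maps $\phi_{V,t}$ expand areas by at most a factor of $2$, and
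$$\mathbf M(\phi_{V,t\#}V)\le\mathbf M(V)-te(V)/2 .$$

The map $\Psi(V)=\phi_{V,1\#}V$ is continuous. It fixes stationary varifolds and decreases the mass of all others. By compactness there is a positive $\eta<\min(L,\epsilon,1)/4$ such that
$$\mathbf M(V)\le L+\eta,\quad \mathbf M(\Psi(V))\ge L-3\eta\quad\Longrightarrow\quad \mathrm{dist}(\Psi(V),\mathcal V\setminus\mathcal N)>\eta. \tag{1}$$

**3.4. Applying the flow to a family.** Let $f$ be as in $(*)$. A fine partition of unity and (F1) give a continuous map $V:I^m\to\mathcal V$ such that $\mathbf M(V(x))\le\mathbf M(f)$ and $V(x)-|f(x)|$ has total variation at most $\delta'$. For $y=(x,t)$ put $\phi_y=\phi_{V(x),t}$. The cycles $\phi_{y\#}f(x)$ need not be close in mass for close values of $y$, so we move them one small piece at a time.

Cutting along generic small spheres, partition $M$ into sets $P_1,\dots,P_N$ such that, for every value $T$ of $f$, each restriction $T_i$ of $T$ to $P_i$ is an integral current of mass at most $\delta'$. Let $1/h$ be a large integer, and put $y_i=h\lfloor y/h+(i-1)/N\rfloor$ coordinatewise. For $T=f(x)$ define
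$$G(y)=\sum_i\phi_{y_i\#}T_i-R(y).$$
Here $R(y)$ is the sum of the currents swept out by $\partial T_i$ under the geodesic homotopies from $\phi_{y_1}$ to $\phi_{y_i}$. Then $G(y)$ is a cycle, $G(x,0)=f(x)$, and $G$ vanishes on $\partial I^m\times I$. Also, $\mathbf M(R(y))\to0$ uniformly as $h\to0$.

Near any point at most $m+1$ of the maps $y\mapsto y_i$ are non-constant. Hence, for small $h$, the map $G$ is a $\delta''$-homotopy, where $\delta''=(4m+7)\delta'$.

As $h\to0$, the differences $G(y)-\phi_{y\#}f(x)$ tend weakly to zero and $\mathbf M(G(y))\le\mathbf M(\phi_{y\#}f(x))+o(1)$, uniformly in $y$. Since $f$ has finitely many values, (F2) and compactness of the cube give
$$\mathrm{dist}(|G(y)|,\phi_{y\#}V(x))\le3\delta'$$
for small $h$. Thus $\mathbf M(G)\le\mathbf M(f)+3\delta'$. Put $g=G(\cdot,1)$ and assume that $3\delta'<\eta$. Then $\mathbf M(g)\le L+2\eta$. By (1), $|g(x)|\in\mathcal N$ whenever $\mathbf M(g(x))\ge L-2\eta$.

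**3.5. Deformations in annuli.** Take a grid on $I^m$ of mesh $h'$ so fine that $g$ varies by at most $\delta''$ on cubes of side $2h'$. Call a vertex $w$ *heavy* if $\mathbf M(g(w))\ge L-2\eta$. Call two vertices *neighbors* if they lie in a common cube of the grid.

Each heavy vertex has $3^m$ annuli from 3.2. We select one for each so that neighbors get disjoint annuli. Among the remaining annuli of all untreated heavy vertices, take one with the least outer radius $r$. Assign it to its vertex, and discard the annuli of the untreated neighbors that meet it. Two remaining annuli of a neighbor are more than $3r$ apart, so that neighbor loses at most one. A vertex has fewer than $3^m$ neighbors, so the process can be completed.

Let $D_w$ be the $\delta''$-family from Definition 2 for $g(w)$ and the selected annulus. Let $\theta_w:I^m\to I$ be continuous, equal to $1$ for $|x-w|_\infty\le h'/2$, and supported in $|x-w|_\infty<h'$. Put
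$$H(x,t)=g(x)+\sum_{w\text{ heavy}}D_w(t\theta_w(x)).$$
Near each $x$ at most $2^m$ terms of the sum are non-zero, and they have disjoint supports. If $\delta''<L-2\eta$, all of them vanish for $x\in\partial I^m$. So $H$ is a $(2^m+1)\delta''$-homotopy.

Because the supports are disjoint, the changes of mass caused by the terms add up. Each is at most $3\delta''$, and it is at most $2\delta''-\epsilon$ when $t\theta_w(x)=1$. Consider a vertex nearest to $x$. If it is heavy, then
$$\mathbf M(H(x,1))\le L+2\eta-\epsilon+3\cdot2^m\delta''.$$
Otherwise $\mathbf M(H(x,1))\le L-2\eta+(3\cdot2^m+1)\delta''$. For small $\delta'$ both bounds are less than $L-\eta$, and $G$ followed by $H$ proves $(*)$. QED.

## 4. Fillings and the Almgren correspondence.

In this section $M$ is oriented. We put the argument of [NR1] in a form in which the filling is only a chain complex.

**Definition 3.** Let $J\ge1$ and $A,\eta>0$. A *$(J,A,\eta)$-filling* of $M$ consists of three objects. The first is a free chain complex $W$ with a finite basis of *cells* of dimension at most $n+1$, in which $\partial\sigma=\sum_\tau[\sigma:\tau]\tau$ with $\sum_\tau|[\sigma:\tau]|\le J$. The second is a subcomplex $W'$ spanned by cells. The third is an assignment $\pi$ of an integral current of dimension $\dim\sigma$ to every $2$-cell $\sigma$ of $W$ and to every cell $\sigma$ of $W'$ of dimension at least $2$. We extend $\pi$ linearly and require the following.

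1. $\mathbf M(\pi\tau)\le A$ for every $2$-cell $\tau$, and $\pi\partial\sigma$ is a cycle for every $3$-cell $\sigma$.
2. For cells of $W'$ we have $\mathbf M(\pi\sigma)\le\eta$, and $\partial\pi\sigma=\pi\partial\sigma$ if $\dim\sigma\ge3$.
3. There is an $(n+1)$-chain $w$ of $W$ with $\partial w\in W'$ and $\pi\partial w=[M]$.

**Proposition 4.** *If $M$ has a $(J,A,\eta)$-filling for every $\eta>0$, then $\alpha(M)\le(2J)^{n-1}A$.*

**Proof.** Assume the contrary, so that Lemma 3 applies with $a=(2J)^{n-1}A$. Let $\delta=\delta_{n-1}\le A$ be small in terms of $M$ and $J$. For $j=n-1,\dots,1$ choose $\delta_{j-1}\le\delta_j/J$ so that $J\delta_{j-1}$ serves as $\delta'$ for $\delta_j$ and $m=j-1$. Take a filling with $\eta=\delta_0$.

We identify $I^{j-1}$ with the *bottom* face $I^{j-1}\times\{0\}$ of $I^j$. We orient $I^j$ so that the bottom enters $\partial I^j$ with the plus sign.

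**4.1. Extension over the skeleta.** For a $2$-cell $\tau$ let $f_\tau$ send the point $I^0$ to $\pi\tau$. For a cell $\sigma$ of dimension $j+2\ge3$ we construct a $\delta_j$-family $f_\sigma$ on $I^j$ of mass at most $(2J)^jA$. It will be equal to
$$g_\sigma=\sum_\tau[\sigma:\tau]f_\tau$$
on the bottom, and to zero on all other faces.

If $j=1$, then $g_\sigma$ is a cycle by condition 1. If $j\ge2$, then $g_\sigma$ vanishes on the bottom of $I^{j-1}$ because $\partial\partial\sigma=0$, and on its other faces because every $f_\tau$ does. So $g_\sigma$ is a based $J\delta_{j-1}$-family of mass at most $J(2J)^{j-1}A$, and Lemma 3 provides $f_\sigma$.

For cells of $W'$ we make a particular choice. If $j=1$, let $f_\sigma(0)=\pi\partial\sigma$ and $f_\sigma=0$ elsewhere. This is allowed because $J\eta\le\delta_1$. If $j\ge2$, then $g_\sigma=0$, and we let $f_\sigma=0$.

**4.2. From families to chains.** Choose a mesh $h$ such that every $f_\sigma$ varies by at most $\delta$ on each cube of the grid. For every $\sigma$ and every oriented cube $e$ of the grid in $I^j$ we define an integral current $Q_\sigma(e)$ of dimension $\dim e+2$, with the following properties.

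- $Q_\sigma=f_\sigma$ on vertices.
- $Q_\sigma=\sum[\sigma:\tau]Q_\tau$ on the bottom, and $Q_\sigma=0$ on the other faces.
- If $\dim e\ge1$, then $\partial Q_\sigma(e)=Q_\sigma(\partial e)$ and $\mathbf M(Q_\sigma(e))\le C\delta$, where $C$ depends only on $M$ and $J$.

We use induction on $j$ and then on $\dim e$. The prescriptions on the faces are compatible, again because $\partial\partial\sigma=0$. For any other cube $e$ of positive dimension, $Q_\sigma(\partial e)$ is a cycle of mass at most a constant times $\delta$. If $\delta$ was chosen small enough, we can fill it by (F3).

For cells of $W'$ we instead put $Q_\sigma([0,h]^j)=\pi\sigma$, and $Q_\sigma=0$ on all other cubes not contained in the bottom. On the bottom the only possibly non-zero value is then $Q_\sigma([0,h]^{j-1})=\pi\partial\sigma$. So the required properties follow from condition 2.

Put $\Phi(\sigma)=Q_\sigma(I^j)$. Then $\partial\Phi(\sigma)=\Phi(\partial\sigma)$ for $\dim\sigma\ge3$, and $\Phi=\pi$ on $W'$. Therefore $[M]=\Phi(\partial w)=\partial\Phi(w)$. But the fundamental cycle does not bound in $M$. QED.

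## 5. Limit spaces and systems of walls.

For $0<\kappa\le1$ call $M$ a *$\kappa$-manifold* if $Ric\ge-\kappa$ and $Sc\ge1/\kappa$. A *blow-up* of a space $Y$ is any pointed limit of rescalings of $Y$, with arbitrary base points.

**Lemma 5.** *A pointed limit of $\kappa_i$-manifolds with $\kappa_i\to0$ does not split off $\mathbb R^{n-1}$.*

**Lemma 6.** *Let $N\ge2$ be an integer and let $Y$ be an $RCD(0,N)$ space. If no blow-up of $Y$ splits off $\mathbb R^{N-1}$, then the Hausdorff measure $\mathcal H^{N-1}(Y)$ is zero.*

Lemma 5 and its proof are essentially known (cf. [CM], [An]). The dimension gap theorem of [CC2] and [DG2] gives $\dim_HY\le N-1$ in Lemma 6. This just fails to be sufficient for us. We refine it using the counting of scales due to Cheeger and Naber [CN].

Now we describe the hypersurfaces. For each $j\ge0$ choose a maximal $2^{-j}$-separated subset of $M$. Its points $a$ are the *indices of level $j$*, and we put $r_a=2^{-j}$. Indices of different levels are regarded as distinct. Choose a smooth $2$-Lipschitz function $d_a$ within $r_a/10$ of $d(a,\cdot)$. A number $t_a\in[2r_a,3r_a]$ determines the *wall* $S_a=\{d_a=t_a\}$ and the domain $D_a=\{d_a<t_a\}$. Both lie in $B(a,4r_a)$, and the domains of each level cover $M$.

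A *cluster* is a non-empty set $E$ of indices whose levels differ by at most one and whose balls $B(a,5r_a)$ intersect pairwise. Each index belongs to at most $c_1=c_1(n)$ clusters. Put $S_E=\bigcap_{a\in E}S_a$.

**Proposition 7.** *There is $\kappa=\kappa(n)>0$ such that in every $\kappa$-manifold the numbers $t_a$ can be chosen with the following properties.*

*(a) For every cluster $E$, the point $(t_a)_{a\in E}$ is a regular value of $(d_a)_{a\in E}$. If $|E|\le n$ and $a\in E$, then $vol_{n-|E|}(S_E)\le c\,r_a^{\,n-|E|}$.*

*(b) No ball of radius $\kappa$ meets $n-1$ walls of level $0$.*

**Proof of Proposition 7 assuming Lemmas 5 and 6.** Let $Y$ be a limit as in Lemma 5. By a diagonal argument its blow-ups are limits of the same kind. Hence $\mathcal H^{n-1}(Y)=0$.

Finite coverings of a ball in $Y$ transfer to the approximating manifolds. Arguing by contradiction, we obtain the following. For every $\eta>0$ there is $\kappa>0$ such that each unit ball in a $\kappa$-manifold is covered by balls $B(x_i,\rho_i)$ with
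$$\rho_i\ge\kappa,\qquad\sum\rho_i^{\,n-1}\le\eta .$$

Let $\eta<10^{-n}$. For each index $a$ of level $0$ fix such a covering of $B(a,1)$, by balls that meet it, and collect all these balls. For a cluster $E$ of level $0$ with $|E|\le n-1$, let $b(E)$ be the sum of $\rho_i^{\,n-1-|E|}$ over those $i$ for which $B(x_i,2\rho_i)$ meets every $S_a$, $a\in E$.

We choose the numbers $t_a$ one at a time, in the order of increasing level. Consider a cluster $E=E'\cup\{a\}$ such that the indices of $E'$ have been treated. By the coarea formula, the mean of $vol(S_E)$ over $t_a\in[2r_a,3r_a]$ is at most $2\,vol(S_{E'})/r_a$. The mean of $b(E)$ is at most $8b(E')$, because $d_a$ varies by at most $8\rho_i$ on $B(x_i,2\rho_i)$. When $E'$ is empty, these two means are at most $cr_a^{n-1}$ and $c\eta$.

There are at most $2c_1$ such quantities. For at least half of the values of $t_a$, none of them exceeds $4c_1$ times its mean. By Sard's theorem we can choose such a value that is regular for $d_a$ on $M$ and on every $S_{E'}$.

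Induction on $|E|$ gives (a), and also $b(E)\le c\eta$ with $c$ independent of $\eta$. Fix $\eta$ so that $c\eta<1$. For $|E|=n-1$ the number $b(E)$ is an integer, so it is zero. Every ball of radius $\kappa$ lies in some $B(x_i,2\rho_i)$, and the indices of any walls of level $0$ that meet this ball form a cluster. This proves (b). QED.

**Proof of Lemma 5.** Suppose that the limit splits, and take the functions $u_1,\dots,u_{n-1}$ from Theorem B(5). Put $X_a=\nabla u_a$, and let $X_n$ be the vector field dual to $*(du_1\wedge\dots\wedge du_{n-1})$. The field $X_n$ may be defined only up to sign, which does not affect the quadratic expressions below. All $|X_a|$, and the averages of all $|\nabla X_a|^2$, are at most $c$.

Let $\chi$ be a cutoff function supported in the interior of $B(p_i,2)$, equal to $1$ on $B(p_i,1)$, with $|\nabla\chi|\le2$. For $Z=\chi X_a$ the integrated Bochner formula gives
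$$\int Ric(Z,Z)=\int\big((\mathrm{div}Z)^2-\mathrm{tr}(\nabla Z\circ\nabla Z)\big)\le c\,vol\,B(p_i,2).$$
The form $\beta=Ric+\kappa_i\langle\cdot,\cdot\rangle$ is non-negative. For large $i$ the frame $X_1,\dots,X_n$ is nearly orthonormal on at least half of the volume of $B(p_i,1)$. There
$$\sum_a\beta(X_a,X_a)\ge\tfrac12\mathrm{tr}\,\beta\ge\frac1{2\kappa_i}.$$
Hence $vol\,B(p_i,1)\le c\kappa_i\,vol\,B(p_i,2)$, contrary to the Bishop–Gromov inequality. QED.

**Proof of Lemma 6.**

**5.1. Conical points.** Call a pair $(x,s)$ *conical* if $v(x,\theta s)\le(1+\theta)v(x,s/\theta)$. We claim that there are $\lambda,\theta\in(0,1)$ such that, in every ball of any radius $s$, the points $x$ with $(x,s)$ conical can be covered by $\lambda^{-(N-7/4)}$ balls of radius $\lambda s$.

Choose $\lambda$ so that this many balls of radius $\lambda/2$ cover a ball of radius $2$ in $\mathbb R^{N-2}$. If no $\theta$ works, let $\theta\to0$, rescale the offending balls to unit size, and pass to a blow-up. The conical points converge to a set of points at which $v$ is constant. By Theorem B(4) each of them is a vertex of a cone structure on the blow-up.

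By Theorem B(3) the blow-up is $\mathbb R^k\times Y'$, where $k\le N-2$ and $Y'$ contains no line. Two distinct vertices $x,x'$ lie on a line: take the ray from $x$ through $x'$ and dilate it about $x'$. So they have the same projection to $Y'$. Thus the limit set lies in a ball of radius $2$ in one copy of $\mathbb R^k$, which contradicts the choice of the offending balls.

**5.2. Points with small measure.** Fix a ball $B=B(p,R)$, and for $\gamma>0$ put
$$T_\ell=\{x\in B:\ v(x,\lambda^\ell)\le\lambda^{-\gamma\ell}\}.$$
In this step $C$ denotes constants independent of $\ell$ and $\gamma$. For $x\in T_\ell$ call $i\in\{0,\dots,\ell-1\}$ *exceptional* if $(x,\lambda^i)$ is not conical.

The intervals $[\theta\lambda^i,\lambda^i/\theta]$ have overlap at most $C$, and all but $C$ of them lie in $[\lambda^\ell,1/\theta]$. The function $v(x,\cdot)$ is monotone, and $v(x,1/\theta)\ge1/C$. Hence there are at most $C(\gamma\ell+1)$ exceptional indices.

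Consider the points with a given set of exceptional indices, and cover them successively by balls of radii $1,\lambda,\dots,\lambda^\ell$. The number of balls is multiplied by at most $C$ at an exceptional step, and by at most $\lambda^{-(N-7/4)}$ at any other step. The exponential growth rate in $\ell$ of the number of possible exceptional sets tends to zero with $\gamma$. So we can fix $\gamma$ such that, for large $\ell$, the set $T_\ell$ is covered by $\lambda^{-(N-3/2)\ell}$ balls of radius $\lambda^\ell$.

**5.3. Almost every tangent cone contains a line.** Fix $\rho>0$ and $K\ge1$, and from now on allow $C$ to depend on them. Let $s<\rho$, and apply Theorem B(2) with $t=1-s/\rho$. It shows that the points of $B(p,R+1)\setminus B(p,\rho)$ which are not midpoints of minimizing segments of length $2s$ have measure at most $Cs$.

Let $U_\ell$ be the set of $x\in B\setminus(T_\ell\cup B(p,2\rho))$ for which $B(x,\lambda^\ell)$ contains no midpoint of a minimizing segment of length $2K\lambda^\ell$. For large $\ell$ these balls lie in a set of measure at most $C\lambda^\ell$, and each has measure at least $\lambda^{(N-\gamma)\ell}$. So $U_\ell$ is covered by $C\lambda^{-(N-1-\gamma)\ell}$ balls of radius $2\lambda^\ell$.

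For the coverings of $T_\ell$ and $U_\ell$, the sums of the $(N-1)$-st powers of the radii are summable in $\ell$. Hence $\mathcal H^{N-1}$-almost every point belongs to only finitely many of these sets. Let $R,K\to\infty$ and $\rho\to0$ along sequences. We find that for almost every $x$, every $K$ and all large $\ell$, the ball $B(x,\lambda^\ell)$ contains the midpoint of a minimizing segment of length $2K\lambda^\ell$. Every tangent cone at such a point contains a line.

**5.4. Induction on $N$.** Suppose that $\mathcal H^{N-1}(Y)>0$. At $\mathcal H^{N-1}$-almost every point the Hausdorff content satisfies
$$\limsup_{r\to0}r^{1-N}\mathcal H^{N-1}_\infty(B(x,r))>0$$
([F], 2.10.19). The content is upper semicontinuous under Gromov–Hausdorff convergence of compact sets. So some tangent cone has positive $\mathcal H^{N-1}$-measure and, by 5.3, has the form $\mathbb R\times Y'$.

For $N=2$ this contradicts the hypothesis. For $N\ge3$ the space $Y'$ is $RCD(0,N-1)$, and none of its blow-ups splits off $\mathbb R^{N-2}$. By induction $\mathcal H^{N-2}(Y')=0$. Then $\mathcal H^{N-1}(\mathbb R\times Y')=0$, a contradiction. QED.

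## 6. Maps with fibers of small area.

This section is needed only for Theorem 2. L. Guth [Gu] constructed maps with small fibers on domains in $\mathbb R^n$. Y. Liokumovich and X. Zhou [LZ] did so on $3$-manifolds of positive Ricci curvature, building one coordinate at a time, as we will.

**Proposition 8.** *Let $Ric\ge-1$, let $0<r\le1$, and let $\psi_1,\dots,\psi_{n-2}$ be $1$-Lipschitz functions on $M$. There is a piecewise linear map $F:M\to\mathbb R^{n-2}$ such that $|F_i-\psi_i|\le cr$ and $\mathcal H^2(F^{-1}(y)\cap B(x,r))\le cr^2$ for all $i,x,y$.*

Let $R=2^m$ be large, and take the triangulation from Theorem C with $\ell=r/R$. Multiply all distances and the functions $\psi_i$ by $1/\ell$. Now $r$ has become $R$, and the $n$-simplices have diameter at most $1$ and volume at least $1/c$. In this section a map is called *linear* if it is affine on each simplex.

For a set $S$ of $n$-simplices, let $S(x,s)$ be the number of its elements that meet $B(x,s)$. We say that $S$ has *type $(a,\beta)$* if
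$$S(x,s)\le a(s/R)^\beta\qquad\text{for all }x\text{ and }1\le s\le R .$$
The same bound then holds for $1\le s\le100R$, with $ca$ in place of $a$.

**Lemma 9.** *Let $S$ have type $(a,\beta)$, where $1+\frac1n\le\beta\le n$, and let $\psi$ be $1$-Lipschitz. There is a non-empty open set of linear functions $G$ such that $|G-\psi|\le10R$ and, for every $t$, the simplices of $S$ that meet $\{G=t\}$ form a set of type $(ca/R,\ \beta-1-\frac1n)$.*

**Proof of Proposition 8 assuming Lemma 9.** We construct piecewise linear maps $F^i=(F_1,\dots,F_i)$, and finite sets $\mathcal L_i$ of linear maps $M\to\mathbb R^i$ of rank $i$ on every $n$-simplex. For all $y\in\mathbb R^i$ they will satisfy two conditions.

- The set $S_y$ of $n$-simplices meeting $(F^i)^{-1}(y)$ has type $(cR^{n-i},\ n-i-\frac in)$.
- The fiber $(F^i)^{-1}(y)$ lies in the union of at most $i!$ fibers of maps from $\mathcal L_i$.

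For $i=0$ this follows from the upper bound on the volumes of balls.

Suppose that $F^i$ is given and $i<n-2$. Simplices are compact, so $S_{y'}\subset S_y$ for all $y'$ near $y$. Triangulate a cube containing $F^i(M)$ so finely that for each vertex $w$ there is a point $y(w)$ with $S_y\subset S_{y(w)}$ throughout the star of $w$. Let $\lambda_w$ be the barycentric coordinates.

Apply Lemma 9 to $S_{y(w)}$ and $\psi_{i+1}$. Choose the resulting function $G_w$ generically, so that $(L,G_w)$ has rank $i+1$ on every $n$-simplex for every $L\in\mathcal L_i$. These maps form $\mathcal L_{i+1}$. Put
$$F_{i+1}=\max_w\big(G_w+30nR\,\lambda_w\circ F^i\big).$$
Then $|F_{i+1}-\psi_{i+1}|\le cR$.

At each point some $\lambda_w$ is at least $1/n$, while the functions $G_w$ differ by at most $20R$. So the maximum is attained only at vertices with $\lambda_w>0$. Hence the fiber of $F^{i+1}$ over $(y,t)$ lies in the union of at most $i+1$ sets
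$$(F^i)^{-1}(y)\cap\{G_w=t-30nR\lambda_w(y)\},\qquad\lambda_w(y)>0 .$$
Both conditions for $i+1$ follow.

Let $F=F^{n-2}$. A fiber of $F$ meets at most $cR^2$ simplices in a ball of radius $R$. In each simplex it lies in at most $(n-2)!$ affine $2$-planes, so its area there is at most $c$. It remains to scale back. QED.

**Proof of Lemma 9.**

**6.1. Minimal cuts.** Here we borrow the use of minimal separating sets from P. Papasoglu [Pa]. For a set $E$ of vertices, let $\partial E$ be the set of simplices *of $S$* that have vertices both in $E$ and outside $E$. We identify a ball with the set of its vertices.

A simplex belongs to $\partial B(x,t)$ only for $t$ in an interval of length at most $1$. Thus, for $1\le s\le R$, there is $t\in[2s,3s]$ with
$$\#\partial B(x,t)\le S(x,3s)/s\le c\,\frac aR\Big(\frac sR\Big)^{\beta-1}. \tag{2}$$

For $j=0,\dots,m$ put $r_j=2^{-j}R$, and choose a maximal $r_j$-separated set $N_j$. For $p\in N_j$ let $E_p$ minimize $\#\partial E$ among the sets with $B(p,r_j)\subset E\subset B(p,7r_j)$. We claim that for all $x$ and $s\ge1$
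$$(\partial E_p)(x,s)\le c\,\frac aR\Big(\frac{\min(s,r_j)}R\Big)^{\beta-1}. \tag{3}$$

If $s\ge r_j$, compare $E_p$ with the ball given by (2) for the center $p$ and the scale $r_j$.

If $s<r_j$, take $B=B(x,t)$ from (2). If $B$ misses $B(p,r_j)$, then $E_p\setminus B$ is a competitor. Otherwise $E_p\cup B$ is a competitor. In both cases its boundary lies in $\partial E_p\cup\partial B$ and contains no simplex that meets $B(x,s)$. Minimality gives $(\partial E_p)(x,s)\le\#\partial B$, which proves (3).

**6.2. An order on the vertices.** Order each $N_j$, in such a way that $\psi$ is non-decreasing on $N_0$. For a vertex $u$, let $p_j(u)$ be the first $p\in N_j$ with $u\in E_p$. Order the vertices lexicographically by $(p_0(u),\dots,p_m(u))$, breaking ties arbitrarily.

Consider an initial segment $E=\{u\le u_*\}$. A simplex of $\partial E$ has vertices $u\le u_*<u'$. Let $j$ be the first level at which $p_j(u),p_j(u_*),p_j(u')$ are not all equal. Then $p_j(u)<p_j(u')$, so the simplex belongs to $\partial E_p$ for $p=p_j(u)$.

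If $j\ge1$, then $p_{j-1}(u)=p_{j-1}(u_*)$, so $d(p,u_*)\le35r_j$. There are at most $c$ such points $p$ at each level. If there is no such $j$, the simplex meets $B(u_*,14)$, and at most $caR^{-\beta}$ simplices of $S$ do so. Finally, a ball of radius $R$ meets at most $c$ of the sets $\partial E_p$ with $p\in N_0$. By (3), for $1\le s\le R$,
$$(\partial E)(x,s)\le c\,\frac aR\sum_{j=0}^m\Big(\frac{\min(s,r_j)}R\Big)^{\beta-1}\le c\,\frac aR\Big(\frac sR\Big)^{\beta-1-\frac1n}\sum_{j\ge0}2^{-j/n}.$$

Let $G$ be any linear function that is strictly increasing on the vertices and satisfies $|G(u)-\psi(p_0(u))|<1$. Such functions form a non-empty open set, and $|G-\psi|\le10R$. A simplex of $S$ that meets $\{G=t\}$ belongs to the boundary of one of the initial segments $\{G\le t\}$ and $\{G<t\}$. QED.

## 7. Proofs of Theorems 1 and 2.

Let $\kappa$ be the constant from Proposition 7, and put $\varepsilon(n)=\kappa^2$. Multiplying the metric tensor by $\kappa$ turns $M$ into a $\kappa$-manifold. It changes lengths and areas by factors that depend only on $n$. So it suffices to prove both theorems for $\kappa$-manifolds.

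**Proof of Theorem 1.** We may assume that $M$ is oriented, since a stationary integral varifold in the orientation cover projects to one of the same mass. Choose the walls as in Proposition 7. We will construct $(c,c,\eta)$-fillings for all $\eta>0$.

Consider the indices of one level $j$, or of two consecutive levels $j,j+1$. Prescribe for each of them whether $d_a-t_a$ is negative, zero or positive. If the resulting subset of $M$ is non-empty, call it a *cell*. (It need not be connected or contractible.) Orient it using the orientation of $M$ and the ordered differentials of the functions that vanish on it.

By Proposition 7(a), the closure of a cell is a manifold with corners. So a cell is an integral current. Its boundary is a signed sum of the cells obtained by changing one non-zero sign to zero. A cell lies in some $D_a$, and at most $c$ of the walls under consideration meet $B(a,4r_a)$. Hence a cell has at most $c$ faces. By (a), a cell of dimension $i$ has mass at most $c\,2^{-ij}$.

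Let $C_j$ be the chain complex spanned by the cells of level $j$, and $C_j'$ the one for the levels $j,j+1$. Subdivision gives chain maps $\iota:C_j\to C_j'$ and $\iota:C_{j+1}\to C_j'$. They send a cell to a signed sum of at most $c$ cells, which represents the same current.

Fix a large $\ell$. The complex $W$ has three kinds of cells:

- the cells of disjoint copies of $C_0,\dots,C_\ell$ and $C'_0,\dots,C'_{\ell-1}$;
- for each map $\iota$ between these complexes and each cell $\sigma$ of its domain, a *prism* $P_\iota\sigma$, with $\partial P_\iota\sigma=\iota\sigma-\sigma-P_\iota\partial\sigma$;
- for each cell $\sigma$ of $C_0$, a *cone* $K\sigma$, with $\partial K\sigma=\sigma-K\partial\sigma$.

Every cell of $W$ has at most $c$ faces, counted with multiplicity. Put $W'=C_\ell$. Let $\pi$ send each cell of the first kind to the corresponding current, and each prism to zero. This is a chain map on the subcomplex spanned by the cells of the first two kinds.

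By Proposition 7(b), the complex $C_0$ has no cells of dimension less than $2$. So no cone has dimension $2$, and $\pi$ is defined on all $2$-cells of $W$, with masses at most $c$. For the same reason, if $K\sigma$ has dimension $3$, then $\pi\partial K\sigma=\sigma$ is a cycle. This verifies condition 1 of Definition 3. Condition 2 holds with $\eta=c\,4^{-\ell}$.

Let $z_j$ be the sum of the $n$-cells of $C_j$, so that $\pi z_j=[M]$. The cycles $z_j$ and $z_{j+1}$ have the same subdivision, so the prisms make them homologous in $W$. Also $z_0=\partial Kz_0$. Hence $z_\ell$ bounds in $W$, which is condition 3.

The constants $c$ do not depend on $\ell$. Proposition 4 now gives $\alpha(M)\le c$. QED.

**Proof of Theorem 2.** Choose the walls as in Proposition 7, and use only those of level $0$. For $1\le i\le n-1$ let $\psi_i(x)$ be the minimum of $\kappa$ and the $i$-th smallest of the distances $d(x,S_a)$. Empty or missing walls are regarded as being at infinite distance. Put $\psi_0=0$. These functions are $1$-Lipschitz, and $\psi_{n-1}\equiv\kappa$ by Proposition 7(b).

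Apply Proposition 8 to $\psi_1,\dots,\psi_{n-2}$, with $r=r(n)$ so small that $|F_i-\psi_i|\le\kappa/(10n)$. Let $\Sigma$ be a component of a fiber of $F$. Each $\psi_i$ varies by at most $\kappa/(5n)$ on $\Sigma$.

Take $x\in\Sigma$. For some $j\in\{0,\dots,n-2\}$ we have $\psi_{j+1}(x)-\psi_j(x)\ge\kappa/n$. Let $s$ be the average of these two values. Then $\psi_j<s<\psi_{j+1}$ everywhere on $\Sigma$. So none of the functions $d(\cdot,S_a)$ takes the value $s$ on $\Sigma$.

If $j\ge1$, then $\Sigma$, being connected, lies in the $s$-neighborhood of one wall. If $j=0$, then $\Sigma$ meets no wall and lies in one domain $D_a$. In both cases $\Sigma$ lies in a ball of radius $5$. This ball is covered by $c$ balls of radius $r$, so $\mathcal H^2(\Sigma)\le c$. QED.

**Remark.** Sections 3 and 4 use no curvature assumption. The scalar curvature enters only through Lemma 5. To prove Theorem 1 under the sole assumption $Sc\ge1$, it would therefore be enough to construct $(c,c,\eta)$-fillings without the Bishop–Gromov inequality.
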